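\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\oo{\mathfrak o}\def\OO{\mathfrak O}
\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\E{\mathbf E}\def\cE{\mathcal E}\def\cL{\mathcal L}\def\e{\mathbf e}
\DeclareMathOperator{\Av}{Av}
\begin{document}

\title{Integral Points on Pencils of Norm Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{\it Abstract}

Let $K/F$ be any finite extension of number fields, and let $P$ be a monic polynomial of any degree whose roots are distinct and lie in $F$. We prove that $N_{K/F}(x)=P(t)$ has an integral model satisfying strong approximation modulo all squarefree ideals prime to a fixed integer. In particular, its integral points are Zariski dense and not thin. The same holds for any number of simultaneous equations $N_{K/F}(x_i)=t+h_i$. The main tool is a transference principle which yields patterns with bounded common difference. An application to sums of two squares is given.

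\bigskip
{\it MSC classification}: 11D57, 11G35, 14G12, 11B30, 11N36

\bigskip
{\it Keywords}: integral point, norm equation, strong approximation, Hilbert property, transference, sum of two squares.

\section*{Introduction}

The equation $N_{K/F}(x)=c$ defines a torsor under a torus. Harari \cite{Ha} proved that integral points on such a torsor are governed by the Brauer--Manin obstruction of Colliot-Th\'el\`ene and Xu \cite{CTX}. Wei and Xu \cite{WX} turned this into an explicit finite criterion, valid for all groups of multiplicative type. The next problem is to let the torsor vary, that is, to find integral points on
$$N_{K/F}(x)=P(t).$$
The fibration theorem of Colliot-Th\'el\`ene and Harari \cite{CTH} does not apply here, since the fibres over the roots of $P$ are not split, and they raised the question already for quadratic $K$. Derenthal and Wei \cite{DW} treated certain cases with $\deg P=2$, and Gundlach \cite{Gu} treated some cases of higher degree under Schinzel's hypothesis; see also \cite{Be}.

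When $F=\Q$ and the roots of $P$ are rational, the \emph{rational} points are understood in every degree, by work of Browning and Matthiesen \cite{BM}; see also \cite{HW}. Their method uses the denominator of $t$ as a second variable. For integral points that variable is missing, and one needs $k$ fixed translates $t+h_1,\dots,t+h_k$ to be norms at the same time. This is an analogue of the prime $k$-tuples problem. For sums of two squares in $\Z$ it was solved by Hooley \cite{Ho} when $k=3$, and Freiberg's recent account \cite{Fr} records only special patterns when $k\geq4$. The dilation graph method used in \cite{Wa} concerns two translates.

We allow every $k$, every pattern and every extension $K/F$, and assume no conjecture. Put $d=[K:F]$. Our main result (Theorem \ref{main}) says that \emph{for distinct integers $h_1,\dots,h_k$ of $F$ there is an integer $D\geq1$ such that every solution of
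$$N_{K/F}(x_i)=t+D^dh_i\qquad(1\leq i\leq k)$$
modulo a squarefree ideal prime to $D$ is the reduction of an integral solution.} The factor $D^d$ changes the integral model but not the variety. We deduce the same statement for $N_{K/F}(x)=P(t)$, and with it the integral form of the Hilbert property studied in \cite{CZ}. We obtain no control at the primes dividing $D$, so the Brauer--Manin question itself remains open (Remark \ref{limits}).

The proof exploits the multiplicativity of norms. If $\lambda+ua$ is a norm, then $(\xi+\lambda)/u+a$ is a norm as soon as $(1+\xi/(\lambda+ua))/u$ is one. Take $\xi$ highly divisible, and let $\lambda$ vary so that the numbers $\lambda+ua$ have only small prime factors. Then one additive pattern becomes a large family of multiplicative patterns, and the average over this family replaces the missing variable.

Several ingredients have known origins. Multiplicative invariance was used to create an extra average by Tao \cite{Ta}, and shifted divisors of a highly divisible number appear in \cite{AGP}. The induction in Lemma \ref{indep} is in the spirit of Bergelson's PET induction \cite{B}. Replacing unbounded factors by bounded ones, one at a time, is the densification of \cite{CFZ}. Section 2 adapts the dual function argument of Green and Tao \cite{GT}. The sieve weights are the usual smoothed Selberg weights, as in \cite{Po}.

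Section 1 proves a positivity property of correlations in an abstract setting, and Section 2 derives from it a recurrence theorem inside a fixed finite set. Section 3 applies that theorem twice: first to construct the family of $\lambda$, and then to produce norms. Strong approximation is deduced in Section 4. Section 5 treats sums of two squares.

Throughout, $n=[F:\Q]$ and $N=N_{K/F}$, and $\oo,\OO$ are the rings of integers of $F,K$. For a prime $\p$ of $F$ we put $\OO_\p=\OO\otimes_\oo\oo_\p$. The absolute norm of an ideal $\mathfrak a$ is $|\mathfrak a|$. We fix a $\Z$-basis of $\oo$ and write $[L]$ for the set of elements with all coordinates in $(-L/2,L/2]$. Averages over finite sets are written $\E$. Limits of bounded sequences are taken along a fixed non-principal ultrafilter. The case $k=1$ being trivial, we assume $k\geq2$.

\section{Positivity in sieved systems}

\begin{definition}
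Let $V$ be a finite set. A system over $V$ consists of an abelian group $\Phi$ containing $V$ as a subset, together with a sequence of the following data (its index is suppressed): a finite abelian group $G$ acting on a finite set $\Omega$, a finite family $\Lambda$ of homomorphisms $\Phi\to G$, and functions $\nu_{v,\epsilon}\geq0$ on $\Omega$ for $v\in V$ and $0<\epsilon\leq1/4$. For $\pi=(\pi^1,\dots,\pi^J)\in\Phi^J$ and $\lambda\in\Lambda^J$ put $\pi(\lambda)=\sum_j\lambda_j(\pi^j)$. We require that
\begin{equation}\label{S}
\lim\ \E_{\omega\in\Omega,\,\lambda\in\Lambda^J}\prod_{i=1}^T\nu_{v_i,\epsilon_i}(\omega+\pi_i(\lambda))=1
\end{equation}
for all $J$ and $T$, all distinct $\pi_1,\dots,\pi_T\in\Phi^J$, all $v_i\in V$ and all $\epsilon_i$ with $\sum\epsilon_i\leq1/4$.
\end{definition}

Fix a system and an integer $m\geq2$, and put $\epsilon_m=(8m\,2^{2^m})^{-1}$. By a function on $\Omega$ we mean a sequence of real functions. A function $g$ is \emph{tame at $v$, of size $C$}, if $|g|\leq\bar g$, where $\bar g$ is a fixed linear combination of $1$ and of functions $\nu_{v,\epsilon}$ with $\epsilon\leq\epsilon_m$, whose coefficients are non-negative with sum $C$. Uniformly bounded functions are tame at every $v$.

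Let $v_1,\dots,v_s$ be distinct, with $s\leq m$, and let $g_i$ be tame at $v_i$. We call $Q=g_1(v_1)\cdots g_s(v_s)$ a \emph{product} of degree $s$, and put
$$\langle Q\rangle=\lim\ \E_{\omega\in\Omega,\,\lambda\in\Lambda}\prod_ig_i(\omega+\lambda(v_i)).$$
If $s<m$ and $v$ differs from all the $v_i$, the function
$$D(\omega)=\E_{\lambda\in\Lambda}\prod_ig_i(\omega+\lambda(v_i-v))$$
is called a \emph{dual function at $v$}. It satisfies $\langle g(v)Q\rangle=\lim\E\,gD$.

\begin{lem}\label{indep}
If $D,D'$ are dual functions at $v$ and $\epsilon\leq\epsilon_m$, then
$$\lim\E\,(\nu_{v,\epsilon}-1)DD'=0.$$
\end{lem}

\begin{proof}
Consider expressions
$$I=\lim\ \E_{\omega,\lambda}\prod_\pi g_\pi(\omega+\pi(\lambda)),$$
where the \emph{position} $\pi$ runs over a finite subset of some $\Phi^J$ and each $g_\pi$ is tame. One position is marked and carries $\nu_{v,\epsilon}-1$. Every other position is either \emph{soft}, in which case $g_\pi$ is a fixed linear combination of $1$ and functions $\nu_{v',\epsilon'}$ with $\epsilon'\leq\epsilon_m$, or \emph{hard}. Each hard position is assigned to an index $j$ at which its coordinate differs from that of the marked position. Let $n_j$ be the number of different $j$-th coordinates among the hard positions assigned to $j$. Call $\sum_j(2^{n_j}-1)$ the weight of $I$.

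The limit in the lemma has this form, with $J=2$, fewer than $2m$ positions, and weight less than $2^m$.

Suppose that $n_j>0$, and let $c$ be the $j$-th coordinate of a hard position assigned to $j$. Replacing $\omega$ by $\omega-\lambda_j(c)$, we may assume $c=0$. The factors with $\pi^j=0$ do not depend on $\lambda_j$. By the Cauchy--Schwarz inequality and \eqref{S},
$$I^2\ll I':=\lim\ \E\prod_{\pi^j=0}\bar g_\pi(\omega+\pi(\lambda))\Big(\E_{\lambda_j}\prod_{\pi^j\neq0}g_\pi(\omega+\pi(\lambda))\Big)^2.$$
Expanding the square replaces $j$ by two indices $j',j''$. A position with $\pi^j=0$ receives the coordinates $(0,0)$ at these indices and becomes soft. Any other position yields two positions, with coordinates $(\pi^j,0)$ and $(0,\pi^j)$. All the new positions are distinct.

The marked position has $\pi^j\neq0$. We mark its first copy and declare the second one soft. The two copies of a hard position assigned to $j$ are assigned to $j'$ and $j''$ respectively, and all other assignments are kept. Then $I'$ has the required form. Moreover $n_{j'}=n_{j''}=n_j-1$, and no other $n_i$ increases, so the weight has decreased.

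After fewer than $2^m$ steps no hard position is left, and there are at most $2m\,2^{2^m}$ positions. The resulting expression vanishes by \eqref{S}, because of the marked factor. Hence all the preceding expressions vanish.
\end{proof}

Taking $D'=1$, we get
\begin{equation}\label{remove}
\langle\nu_{v,\epsilon}(v)\,Q\rangle=\langle Q\rangle
\end{equation}
for $\epsilon\leq\epsilon_m$ and every product $Q$ of degree less than $m$ which does not involve $v$.

We equip the ultraproduct of the sets $\Omega$ with its Loeb probability measure. A uniformly bounded function $g$ defines an element of $L^\infty$ with $\int g=\lim\E g$, and every element of $L^\infty$ arises in this way.

\begin{lem}\label{riesz}
(1) A dual function $D$ defines an element of $L^\infty$, bounded by the product of the sizes of its factors. If one factor $g$ is uniformly bounded, then $\|D\|_2$ is at most $\|g\|_2$ times the product of the sizes of the others.

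(2) If $g$ is tame at $v$ of size $C$, there is $Z\in L^2$ with $\|Z\|_2\leq C$ such that $\lim\E\,gD=\int ZD$ for all dual functions $D$ at $v$.
\end{lem}

\begin{proof}
(1) Let $\bar D$ be obtained by replacing each $g_i$ by $\bar g_i$, and let $C$ be the product of the sizes. Then $|D|\leq\bar D$, and $\lim\E(\bar D-C)^2=0$ by \eqref{S}. So $D$ agrees in mean square with its truncation at $\pm C$. For the second assertion, pair $D$ with a bounded function $g'$, majorize all factors other than $g$ and $g'$, and remove them by \eqref{remove}. What remains is at most $\|g\|_2\|g'\|_2$.

(2) Let $Y$ be a linear combination of dual functions at $v$. Lemma \ref{indep} gives
$$(\lim\E\,gY)^2\leq\lim\E\,\bar g\cdot\lim\E\,\bar gY^2=C^2\|Y\|_2^2.$$
Now apply the Riesz representation theorem.
\end{proof}

The square of a tame function may have unbounded mean. The next result shows that the diagonal terms of a square can nevertheless be discarded without losing positivity.

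\begin{prop}\label{psd}
Given $m,J,C$ and $\tau>0$, there is an integer $U\geq2$ such that the following holds in every system. Let $Q$ be a product of non-negative functions, and let each of $H_1,\dots,H_U$ be a linear combination of $J$ products. Assume that all coefficients and sizes are bounded by $C$, that $Q,H_1,\dots,H_U$ involve pairwise disjoint subsets of $V$, and that each $QH_iH_{i'}$ has degree at most $m$. Then
$$\E_{i\neq i'}\langle QH_iH_{i'}\rangle\geq-\tau.$$
\end{prop}

\begin{proof}
Suppose first that all factors of all the $H_i$ are bounded by a constant independent of $U$. Then the pointwise inequality $Q(\sum H_i)^2\geq0$ shows that the average is at least $-O(1/U)$.

We reduce to this case in at most $m$ rounds. In each round one further factor of each product in each $H_i$ is replaced by a bounded function, and the average changes by at most $\tau/2m$. The new bounds depend only on $m,J,\tau$ and the bound $C$ at the start of the round. The implied constants below depend only on $m,J$ and that $C$.

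Let $P_\alpha$ run over the $UJ$ products, and let $g_\alpha$ be the factor to be replaced. (If none is left, $P_\alpha$ is not changed.) Let $Z_\alpha$ be given by Lemma \ref{riesz}(2), and let $M_0$ be a large integer. Among the first $M_0$ terms of the sequence $M_0,M_0^2,M_0^4,\dots$ there is a number $M$ with
$$\E_\alpha\gamma_\alpha^2\leq C^2/M_0,\qquad\text{where }\gamma_\alpha=\|Z_\alpha1_{M<|Z_\alpha|\leq M^2}\|_2.$$
We replace $g_\alpha$ by $Z'_\alpha=Z_\alpha1_{|Z_\alpha|\leq M}$.

Consider $\langle QP_\alpha P_\beta\rangle$, where $P_\alpha$ and $P_\beta$ belong to different $H_i$. Replacing $g_\alpha$ changes it by $\int(Z_\alpha-Z_\alpha')D$ with $\|D\|_\infty\ll1$, which is $O(1/M)$. Replacing $g_\beta$ afterwards changes it by $\int(Z_\beta-Z'_\beta)D'$, where $Z'_\alpha$ is one of the factors of $D'$. By Lemma \ref{riesz}(1), $\|D'\|_2\ll1$ and $\|D'\|_\infty\ll M$. Splitting the integral at $|Z_\beta|=M^2$ bounds it by $O(\gamma_\beta+1/M)$. So the average changes by $O(M_0^{-1/2})$, which is small enough if $M_0$ is large.
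\end{proof}

\section{Patterns with bounded difference}

Fix distinct $h_1,\dots,h_k\in\oo$. An \emph{edge} of $V=[L]\times[R]$ is a $k$-tuple of elements of $V$ of the form
\begin{equation}\label{edge}
v_i=(j+\rho^dh_i,\ x+rh_i),\qquad j\in\oo,\quad\rho\in\Z\setminus\{0\},\quad x,r\in F.
\end{equation}

\begin{definition}\label{family}
Let $0<\delta\leq1/4$. A $\delta$-family in a system over $V$ consists of functions $A_v$ and $B_{v,\eta}$, for $v\in V$ and $0<\eta\leq\delta$, such that

(1) $\lim\E A_v\geq\delta$;

(2) for $\epsilon\leq\eta$ one has $0\leq A_v\leq B_{v,\eta}\leq\delta^{-1/\eta}\epsilon^{-1}\nu_{v,\epsilon}$ and $A_v\leq\epsilon^{-1}\nu_{v,\epsilon}$;

(3) $|\langle\prod_{v\in P}B_{v,\eta}(v)\rangle-1|\leq\eta/\delta$ for all $P\subseteq V$ with $\#P\leq2^{k^2}$.
\end{definition}

\begin{thm}\label{rec}
For every $\delta$ there are $L$ and $R$ such that every $\delta$-family in a system over $[L]\times[R]$ satisfies
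$$\langle A_{v_1}(v_1)\cdots A_{v_k}(v_k)\rangle>0$$
for some edge $(v_1,\dots,v_k)$.
\end{thm}

The proof occupies the rest of this section. Choose $c>0$ small in terms of the $h_i$. If $x_1,\dots,x_k\in[cR]$ satisfy $x_i\equiv x+rh_i\bmod R$, then
$$(h_2-h_1)(x_i-x_1)=(h_i-h_1)(x_2-x_1),$$
because the two sides are small and congruent. Hence $x_i=x'+r'h_i$ for some $x',r'\in F$.

Put $\delta'=c^n\delta$. By the polynomial Szemer\'edi theorem \cite[Theorem B]{BL}, there is $L$ such that every subset of $[L]$ of density at least $\delta'/4$ contains a tuple $(j+\rho^dh_i)_i$ with $\rho\in\Z\setminus\{0\}$. We call such a tuple in $[L]$ a \emph{pattern}.

Assume that, with this $L$, there is a counterexample for every prime number $R$. Identify $[R]$ with $\oo/R$, and replace $A_{(j,x)}$ by $0$ when $x\notin[cR]$.

We first pass to the limit in $R$. Fix $\eta$. A \emph{monomial} is a product of symbols $A_j(\ell)$ and $B_j(\ell)$, where $j\in[L]$ and the $\ell$ are distinct non-zero linear forms over $F$ in finitely many variables. For large $R$, give the variables independent uniform values in $\oo/R$. With probability $1-O(1/R)$ the forms take distinct values. The monomial then becomes a product of the functions $A_v$ and $B_{v,\eta}$ at the points $v=(j,\ell)$. Take $\langle\cdot\rangle$, average over these values of the variables, and let $R\to\infty$. We call the result $\cE$ of the monomial, and extend $\cE$ linearly.

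By Definition \ref{family}(2), all these functions are tame for every $m$, with sizes independent of $R$. In particular $\cE$ is finite. It is invariant under invertible linear changes of the variables, and on monomials in the symbols $A$ it does not depend on $\eta$. Our assumptions give
\begin{equation}\label{zero}
\cE A_j(x)\geq\delta',\qquad\cE\prod_iA_{j_i}(x+rh_i)=0\quad\text{for every pattern }(j_i).
\end{equation}

An \emph{average} is a formal expression $\Av_zP$, where $P$ is a monomial and $z$ is a set of variables, called bound, such that every form in $P$ involves a bound variable. The other variables are called free. Let $\mathcal A$ be the polynomial algebra over $\mathbb R$ on all averages. If $Q$ is a monomial in the free variables and $Y\in\mathcal A$, we define $\cE(QY)$ as follows: in each term of $Y$, give the factors disjoint sets of bound variables and erase the signs $\Av$.

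\begin{lem}\label{pos}
Let $Y\in\mathcal A$, and let $Q$ be a product of symbols $A$, $B$ and $B-A$ at distinct forms in the free variables. Then $\cE(QY^2)\geq0$. If $Q$ contains only symbols $A$, then
$$\cE(QY)^2\leq M\,\cE(Y^2),$$
where $M$ depends only on $\delta$ and the degrees of $Q$ and $Y$ in the symbols, and not on $\eta$.
\end{lem}

\begin{proof}
Take $m\geq2$ at least the degree of $QY^2$. Write $Y$ as the average of a linear combination $H(z)$ of monomials, and take $U$ independent copies $z_1,\dots,z_U$ of the bound variables. With probability $1-O_U(1/R)$, Proposition \ref{psd} applies to $Q$ and the $H(z_i)$. Averaging and letting $R\to\infty$ gives $\cE(QY^2)\geq-\tau$ for every $\tau>0$.

Let $\epsilon=\min(\delta,\epsilon_m)$. The same argument works when one factor $A_v$ of $Q$ is replaced by the non-negative function $\epsilon^{-1}\nu_{v,\epsilon}-A_v$. Together with \eqref{remove}, this lets us delete that factor at the cost of $\epsilon^{-1}$. Thus $\cE(QY^2)\leq\epsilon^{-\deg Q}\cE(Y^2)$ when $Q$ contains only symbols $A$. Finally, positivity gives $\cE(QY)^2\leq\cE(Q)\cE(QY^2)$.
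\end{proof}

Let $\mathcal C=\{h_i-h_{i'}:i\neq i'\}$. Let $\mathcal D\subseteq\mathcal A$ be the subalgebra generated by the averages
\begin{equation}\label{special}
\Av_{r,z}\prod_\alpha A_{j_\alpha}(x+c_\alpha r+\ell_\alpha(z)),\qquad c_\alpha\in\mathcal C,
\end{equation}
where the linear forms $\ell_\alpha$ may be zero. Its elements have the single free variable $x$, for which we may substitute a form. If each $g_i$ is a symbol $A_j$ or an element of $\mathcal D$, then
\begin{equation}\label{dual}
\Av_r\prod_{i\neq i_0}g_i(x+r(h_i-h_{i_0}))
\end{equation}
expands into averages of the shape \eqref{special}, and so defines an element of $\mathcal D$.

\begin{lem}\label{unif}
For $Y\in\mathcal D$, one has $\cE(B_j(x)Y)\to\cE(Y)$ as $\eta\to0$.
\end{lem}

\begin{proof}
A product of two averages \eqref{special}, with bound variables $r$ and $r'$, becomes a single such average after the substitution $r'=r+z'$. So it suffices to treat
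$$\cE\Big((B_j(x)-1)\prod_{c\in\mathcal C}Q_c\Big),$$
where $Q_c$ is a monomial in symbols $A$ at forms $x+cr+\ell(z)$.

Introduce variables $u_c$ for $c\in\mathcal C$. Replace $x$ by $x+\sum u_c$ and $r$ by $r-\sum u_c/c$. Then $Q_c$ does not involve $u_c$, while all the other forms do. For each $c$ in turn, apply the second part of Lemma \ref{pos}, taking for $Q$ the product of all current copies of $Q_c$, and for $Y$ the average over $u_c$ of the remaining factors. After $s=\#\mathcal C\leq k^2$ steps we reach
$$\cE\prod_{\iota\in\{0,1\}^{\mathcal C}}\Big(B_j\big(x+\textstyle\sum_cu_c^{(\iota_c)}\big)-1\Big).$$
This is $O(\eta)$ by Definition \ref{family}(3). None of the constants depends on $\eta$, so the original expression is $O(\eta^{1/2^s})$.
\end{proof}

Write $x_i=x+rh_i$. For $I\subseteq\{1,\dots,k\}$, any $i_0$, any $j_i\in[L]$ and any $Y\in\mathcal D$, we have
\begin{equation}\label{dom}
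0\leq\cE\Big(Y(x_{i_0})^2\prod_{i\in I}A_{j_i}(x_i)\Big)\leq\cE(Y^2).
\end{equation}
Indeed, by Lemma \ref{pos} the middle term does not decrease when one factor $A_{j_i}(x_i)$ is replaced by $B_{j_i}(x_i)$. Take $x_i$ as the free variable and average the other factors over $r$. They form an element of $\mathcal D$, so Lemma \ref{unif} removes $B_{j_i}(x_i)$. Now use induction on $\#I$.

We shall use the following standard fact. Let $\theta$ be a linear functional on a commutative real algebra, non-negative on squares. Suppose that the elements $b_\alpha$ satisfy
$$\limsup_{p\to\infty}\theta(b_\alpha^{2p})^{1/2p}\leq C_\alpha.$$
Then, on polynomials in the $b_\alpha$, the functional $\theta$ is integration against a measure of mass $\theta(1)$ on $\prod[-C_\alpha,C_\alpha]$. (Repeated use of the Cauchy--Schwarz inequality shows that multiplication by $b_\alpha$ has norm at most $C_\alpha$ for the form $\theta(YY')$. One then applies the spectral theorem.)

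In particular, the elements $b\in\mathcal D$ with $\|b\|_\infty:=\limsup\cE(b^{2p})^{1/2p}<\infty$ form an algebra $\mathcal B$. We may regard them as bounded functions generating a probability space, on which $\cE$ is the integral.

\begin{lem}\label{bounded}
Suppose that each $g_i$ is a symbol $A_j$ or an element of $\mathcal B$ with $\|g_i\|_\infty\leq1$. Then the element $D$ defined by \eqref{dual} lies in $\mathcal B$, and $\|D\|_\infty\leq1$.
\end{lem}

\begin{proof}
Let $I$ be the set of $i\neq i_0$ for which $g_i$ is a symbol. For $Y\in\mathcal D$ put
$$\theta(Z)=\cE\Big(Z\,Y(x_{i_0})^2\prod_{i\in I}g_i(x_i)\Big),\qquad Z\in\mathcal A.$$
This functional is non-negative on squares, and $\theta(1)\leq\cE(Y^2)$ by \eqref{dom}. Let $i\notin I\cup\{i_0\}$. Averaging over $r$ with $x_i$ fixed gives $Z_i\in\mathcal D$, independent of $p$, with
$$\theta(g_i(x_i)^{2p})=\cE(g_i^{2p}Z_i)\leq\cE(Z_i^2)^{1/2}.$$
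So these $g_i(x_i)$ are bounded by $1$ for the measure attached to $\theta$. It follows that $|\cE(DY^2)|\leq\cE(Y^2)$. Multiplication by $D$ is therefore a symmetric operator of norm at most $1$ on $\mathcal D$, and $\cE(D^{2p})\leq1$ for all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rec}]
By \eqref{dom}, $0\leq\cE(A_j(x)b^2)\leq\cE(b^2)$ for $b\in\mathcal B$. Hence there is a measurable function $0\leq\phi_j\leq1$ with $\cE(A_j(x)b)=\int\phi_jb$ for all $b\in\mathcal B$. Given $0<\tau<\delta'/4$, the Stone--Weierstrass theorem provides $b_j\in\mathcal B$ with $0\leq b_j\leq1$ and $\|b_j-\phi_j\|_2\leq\tau$.

Replace the factors $A_{j_i}$ in \eqref{zero} by the $b_{j_i}$, one at a time. Each step changes the value by $\int(\phi_{j_i}-b_{j_i})D$, with $D$ as in Lemma \ref{bounded}. Thus
\begin{equation}\label{small}
\cE\prod_ib_{j_i}(x+rh_i)\leq k\tau\qquad\text{for every pattern }(j_i).
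\end{equation}

Now consider the elements $b_j(x+jy)$ of $\mathcal A$, for $j\in[L]$. Under $\cE$ they have a joint distribution on $[0,1]^{[L]}$, and each has mean at least $3\delta'/4$. With probability at least $\delta'/4$ their average is at least $\delta'/2$. In that event the set of $j$ with $b_j(x+jy)\geq\delta'/4$ has density at least $\delta'/4$, and so contains a pattern. Therefore
$$\sum_{(j+\rho^dh_i)_i}\cE\prod_ib_{j+\rho^dh_i}\big((x+jy)+(\rho^dy)h_i\big)\geq(\delta'/4)^{k+1},$$
where the sum is over the finitely many patterns. After a linear change of variables, each term is of the form \eqref{small}. This is a contradiction when $\tau$ is small.
\end{proof}

\section{Construction of two systems}

Let $X$ and $w$ tend to infinity with $w\leq\log X$. Put
$$W=\prod_{p\leq w}p,\qquad\cL=\operatorname{Res}_{s=1}\zeta_F(s)\cdot\prod_{\p\mid W}(1-|\p|^{-1})\cdot\log X.$$
Fix a smooth function $\chi:\mathbb R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$, and let $c_\chi=\int_0^\infty\chi'^2$. For $z\in\oo$ define
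$$\nu_\epsilon(z)=\frac{\epsilon\cL}{c_\chi}\Big(\sum_{\mathfrak d\mid z,\ (\mathfrak d,W)=1}\mu(\mathfrak d)\,\chi\Big(\frac{\log|\mathfrak d|}{\epsilon\log X}\Big)\Big)^2.$$
Call $z$ \emph{$\eta$-rough} if it has no prime divisor $\p\nmid W$ with $|\p|\leq X^\eta$. The next lemma is the usual computation (compare \cite[\S4]{Po}), with the uniformity we need.

\begin{lem}\label{sieve}
Let $z_i(t)=\alpha_it+\beta_i$ for $1\leq i\leq T$, where $\alpha_i,\beta_i\in\oo$ and every prime divisor of $\alpha_i$ divides $W$. Put
$$\Delta=\prod_{i<j}(\alpha_i\beta_j-\alpha_j\beta_i),\qquad\sigma=\sum_{\p\mid\Delta,\ \p\nmid W}|\p|^{-1},\qquad I=\E_{t\in[X]}\prod_i\nu_{\epsilon_i}(z_i(t)),$$
where $\sum\epsilon_i\leq1/4$. Then, with constants depending only on $F,\chi,T$ and the $\epsilon_i$:

(1) $I\ll(\log X)^{O(1)}$;

(2) if $\Delta\neq0$, then $I\ll e^{O(\sigma)}$;

(3) if $\Delta\neq0$ and $\sigma=o(1)$, then $I=1+o(1)$. Moreover, for fixed $\eta\leq1/4$, the $t$ for which some $z_i(t)$ is not $\eta$-rough contribute $O(\eta)+o(1)$.
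\end{lem}

\begin{proof}
Expanding the squares gives $O(X^{1/2})$ terms. Each restricts $t$ to at most one residue class, and the proportion of $[X]$ in that class is its density plus $O(1/X)$. So we may treat the residues of $t$ modulo different primes as independent and uniform.

Write $e^a\chi(a)=\int\psi(\xi)e^{-\sqrt{-1}a\xi}d\xi$ with $\psi$ rapidly decreasing. Put $s_i=(1+\sqrt{-1}\,\xi_i)/(\epsilon_i\log X)$, and define $s_i'$ likewise. Then
$$I=\prod_i\frac{\epsilon_i\cL}{c_\chi}\int\prod_{\p\nmid W}E_\p\prod_i\psi(\xi_i)\psi(\xi_i')\,d\xi_i\,d\xi_i'+o(1),$$
where
$$E_\p=\E_{t\bmod\p}\prod_{i:\ \p\mid z_i(t)}(1-|\p|^{-s_i})(1-|\p|^{-s_i'}).$$
The Euler product is $O((\log X)^{O(1)})$. This proves (1), and allows us to restrict the integral to $|\xi_i|,|\xi_i'|\leq(\log X)^{1/2}$. We have
$$E_\p=(1+\theta_\p)\prod_i\frac{(1-|\p|^{-1-s_i})(1-|\p|^{-1-s_i'})}{1-|\p|^{-1-s_i-s_i'}},$$
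with $\theta_\p\ll|\p|^{-2}$ if $\p\nmid\Delta$, and $\theta_\p\ll|\p|^{-1}$ in all cases. In the range considered,
$$\prod_{\p\nmid W}(1-|\p|^{-1-s})\sim\frac{s\log X}{\cL}.$$
The integral of $\psi(\xi_i)\psi(\xi_i')\,s_is_i'/(s_i+s_i')$ is $c_\chi/(\epsilon_i\log X)$. This gives (2) and the first part of (3).

Imposing $\p\mid z_i(t)$ for one prime $\p\nmid W$ replaces $E_\p$ by $O(|s_i|\,|\p|^{-1}\log|\p|)$. Summing over $|\p|\leq X^\eta$ gives the second part.
\end{proof}

Both systems below come with maps $z_v:\Omega\to\oo$ whose values have absolute norm at most $X^{3n}$, and in both we take $\nu_{v,\epsilon}=\nu_\epsilon\circ z_v$. Fix $\epsilon_0\leq2^{-k^2-2}$, where $k$ is the length of the pattern in use. Given sets $\mathcal S_v$ of $\epsilon_0$-rough elements, put
\begin{equation}\label{AB}
A_v=(\nu_{\epsilon_0}1_{\mathcal S_v})\circ z_v,\qquad B_{v,\eta}=(\nu_{\epsilon_0}1_{\eta\text{-rough}})\circ z_v.
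\end{equation}
An $\eta$-rough value $z$ has at most $3n/\eta$ prime divisors outside $W$, and $\nu_\epsilon(z)=\epsilon\cL/c_\chi$ for $\epsilon\leq\eta$. This gives condition (2) of Definition \ref{family}. In both systems \eqref{S} will follow from Lemma \ref{sieve}(3), after discarding terms of total contribution $o(1)$; the same part of the lemma then gives condition (3). Consequently, \emph{if $z_v$ lies in $\mathcal S_v$ on a proportion at least $c_0/\cL$ of $\Omega$, then \eqref{AB} is a $\delta$-family with $\delta$ depending only on $F,k,\epsilon_0$ and $c_0$.}

The first system is additive. It supplies many copies of a given pattern, made of norms with small prime factors.

\begin{prop}\label{base}
Let $a_1,\dots,a_l\in\oo$ be distinct, and let $q,g$ be positive integers. For arbitrarily large integers $y$ there are $0\neq u\in q\oo$ and finite sets $\mathcal P,\Lambda\subset\oo$ such that

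(1) the elements of $\mathcal P$ lie in $N(\OO)$ and generate distinct prime ideals not dividing $u$;

(2) the norms to $\Q$ and the conjugates of $u$ and of the elements of $\mathcal P$ are at most $y$ in absolute value;

(3) $\#\Lambda\geq y^g$, and the elements of $\Lambda$ are congruent to each other modulo $u^2$;

(4) for $\lambda\in\Lambda$, each $\lambda+ua_i$ is a product of $6g$ elements of $\mathcal P$.
\end{prop}

\begin{proof}
We may assume $l\geq2$. Let $y\to\infty$ with everything else fixed. Consider the primes $\p$ with $\sqrt y<|\p|\leq y$ which split completely in the Hilbert class field of $K$. Each has a generator in $N(\OO)$. After multiplying it by the $d$-th power of a unit, we may assume that its conjugates are $O(|\p|^{1/n})$. Let $\mathcal P$ be the set of these generators, and $\mathcal S$ the set of products of $6g$ of them.

By Chebotarev's theorem, the sum of the reciprocals of the absolute norms of the elements of $\mathcal S$ is $\gg1$. So for some $M\in[y^{3g},y^{6g}]$ there are $\gg M/\log M$ elements of $\mathcal S$ with absolute norm in $[M,2M]$. They lie in a box of side $O(M^{1/n})$.

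Put $X=\lfloor M^{1/2n}\rfloor$ and $w=(\log\log X)^3$. The elements of $\mathcal S$ are prime to $W$, and they are $\epsilon_0$-rough if $\epsilon_0\leq1/(6g)$. Partition $\oo$ into cells $\beta+W[X]$. By the pigeonhole principle, some cell with $\beta$ prime to $W$ contains $\gg X^n/\cL$ of the elements just found.

Take $G=\Omega=\oo/X$, identified with $[X]$, and $\Phi=\oo$. As homomorphisms take the multiplications by the integers $1\leq\lambda\leq\exp\sqrt w$. Put $z_v(t)=Wt+\beta$ and $\mathcal S_v=\mathcal S$.

We check \eqref{S} for an arbitrary finite set $V\subset\oo$. Reduction modulo $X$ affects only a proportion $X^{-1+o(1)}$ of the $t$, and these are negligible by the divisor bound. So we may use the forms $W(t+\pi_i(\lambda))+\beta$. Two of them coincide with probability $O(\exp(-\sqrt w))$, and this case is negligible by Lemma \ref{sieve}(1). Otherwise $\Delta$ has $O(\sqrt w)$ prime divisors outside $W$, so $\sigma=o(1)$ and Lemma \ref{sieve}(3) applies. Thus \eqref{AB} is a $\delta$-family, with $\delta$ independent of $V$.

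Take $L,R$ from Theorem \ref{rec} for the pattern $(a_i)$. Embed $[L]\times[R]$ in $\oo$ by a linear form, so that each edge becomes $(o+sa_i)_i$ with $s\neq0$. After scaling the form, we have $s\in q\oo$, and hence $o\in\oo$, for all edges. By the theorem, for arbitrarily large $y$ there are an edge, an integer $\lambda$ and $X^{n-o(1)}$ values of $t$ such that
$$\beta+W(t+\lambda o)+(W\lambda s)a_i\in\mathcal S\qquad(1\leq i\leq l).$$
Put $u=W\lambda s$. Its conjugates are at most $y^{o(1)}$, so it is prime to $\mathcal P$. At least $X^{n-o(1)}\geq y^g$ of the elements $\beta+W(t+\lambda o)$ lie in one class modulo $u^2$, and we take these as $\Lambda$.
\end{proof}

The second system is multiplicative. It removes the unbounded factor $u$.

\begin{thm}\label{core}
Given $K/F$ and $h_1,\dots,h_k$, there are $L,R$ with the following property. Let $a_v$, for $v\in V=[L]\times[R]$, be any distinct elements of $\oo$. Let $\Sigma$ be a finite set of primes containing those which ramify in $K$ and those of norm at most $\#V$. For $\p\in\Sigma$, let $b_\p\in\oo_\p$ and $x_{v,\p}\in\OO_\p$ satisfy
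$$N(x_{v,\p})=b_\p+a_v\neq0\qquad(v\in V).$$
Then there are $b\in\oo$, as close as we wish to the $b_\p$, an edge $e$, and $x_v\in\OO$ for $v\in e$, such that
$$N(x_v)=b+a_v\qquad\text{and}\qquad x_v\in x_{v,\p}\OO_\p^\times\quad(\p\in\Sigma).$$
\end{thm}

\begin{proof}
For arbitrary $V$ we shall construct a system and a $\delta$-family with $\delta$ depending only on $K/F$ and $k$. Then $L,R$ are taken from Theorem \ref{rec}.

\emph{The system.} Let $\mathfrak a_v\subseteq\OO$ be the ideal generated by $x_{v,\p}$ at each $\p\in\Sigma$ and trivial elsewhere, and put $\mathfrak c_v=N\mathfrak a_v$. Choose an integer $q$ divisible by all $\p\mathfrak c_v$ with $\p\in\Sigma$. We also require that, for $\p\in\Sigma$, the congruence $b\equiv b_\p\bmod q\oo_\p$ give the desired approximation and imply
$$(b+a_v)/(b_\p+a_v)\in N(\OO_\p^\times)\qquad(v\in V).$$

The terms of the sequence are indexed by $g=1,2,\dots$. For each $g$, apply Proposition \ref{base} to the $a_v$, with $y\geq2^g$. Put
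$$w=y,\qquad X=\lfloor\exp(y^{3n+3})\rfloor,\qquad J_0=y^2\,\#(\oo/u^2)^\times.$$
Write $\lambda_v=\lambda+ua_v$ for $\lambda\in\Lambda$, and fix one $\lambda^*\in\Lambda$. Choose $b_0\in\oo$ with $b_0\equiv b_\p\bmod u\oo_\p$ for $\p\in\Sigma$, and such that all $b_0+a_v$ are units at the other primes dividing $u$. This is possible because those primes have norm greater than $\#V$. Choose $\varpi_0\in\oo$, with conjugates at most $e^{O(y)}$, whose prime divisors are exactly the primes dividing $W$ but not $u$.

For $\e\in(\Z/J_0)^{\mathcal P}$ put
$$\xi(\e)=\varpi_0\prod_{\varpi\in\mathcal P}\varpi^{e_\varpi},\qquad\text{with representatives }J_0\leq e_\varpi<2J_0.$$
Its conjugates have absolute value $X^{o(1)}$. Let $G$ be the kernel of the natural map $(\Z/J_0)^{\mathcal P}\to(\oo/u^2)^\times$. It acts on $\Omega=(\Z/J_0)^{\mathcal P}\times[X]$ through the first factor. Choose $c_\e\in\oo$, depending only on $\e$ modulo $G$ and with conjugates at most $y^{O(1)}$, such that
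$$\xi(\e)c_\e\equiv ub_0-\lambda^*\bmod u^2.$$
Define
$$z_v(\e,t)=\frac1u\Big(1+\frac{\xi(\e)(c_\e+u^2t)}{\lambda_v^*}\Big).$$
This lies in $\oo$, and
\begin{equation}\label{cong}
\lambda_v^*z_v\equiv b_0+a_v\bmod u,\qquad uz_v\equiv1\bmod\varpi_0.
\end{equation}
As a function of $t$ it has the form $\alpha t+\beta$, where $\alpha=u\xi(\e)/\lambda_v^*$ has the same prime divisors as $W$.

Let $\Phi=\Z^V$, with $V$ as its basis. Regard $\lambda\in\Lambda$ as the homomorphism sending $v$ to the exponent vector of $\lambda_v^*/\lambda_v$. This vector lies in $G$ by Proposition \ref{base}(3).

\emph{Verification of \eqref{S}.} Let $\pi_1,\dots,\pi_T\in\Phi^J$ be distinct. For $\lambda\in\Lambda^J$ put
$$\gamma_i=\frac1{\lambda^*_{v_i}}\prod_{j,v}\Big(\frac{\lambda_v^*}{\lambda_j+ua_v}\Big)^{\pi_i^j(v)}.$$
For $i\neq i'$, the quotient $\gamma_i/\gamma_{i'}$ is a non-constant rational function of bounded degree in at least one $\lambda_j$. So it equals $1$ with probability $O(y^{-g})$. As $\log X=y^{O(1)}$ and $g\to\infty$, this case is negligible by Lemma \ref{sieve}(1).

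Suppose now that the $\gamma_i$ are distinct. Their exponent vectors have entries $O(g)$, so they are distinct modulo $J_0$. For fixed $\e$, the factors of $\Delta$ are the differences of the numbers $\xi(\e+\pi_i(\lambda))/\lambda^*_{v_i}$. Hence $\Delta\neq0$, and $\Delta$ has at most $y^{O(1)}$ prime divisors. Mertens' theorem gives $\sigma=O(1)$.

For all but a proportion $O(g^2/J_0)$ of the $\e$, no exponent leaves the interval $[J_0,2J_0)$ when $\pi_i(\lambda)$ is added. The exceptional $\e$ are negligible by Lemma \ref{sieve}(2). For the others, the factors of $\Delta$ are $\xi(\e)(\gamma_i-\gamma_{i'})$. Since $\gamma_i-\gamma_{i'}$ has height $y^{O(g)}$, we get $\sigma=O(g/y)=o(1)$, and Lemma \ref{sieve}(3) applies.

\emph{Density.} Let $\mathcal S_v$ be the set of $\epsilon_0$-rough elements of $\{N(x):x\in\mathfrak a_v\}$, where $\epsilon_0$ is small in terms of $K$ and $k$. In this step the implied constants depend only on $K/F$ and $\epsilon_0$, once $g$ is large.

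Fix $\e$, write $z_v=\alpha t+\beta$, and put $\mathfrak m=\alpha\mathfrak c_v^{-1}$. This integral ideal has the same prime divisors as $W$. We count the $x\in\mathfrak a_v$ such that $N(x)\equiv\beta\bmod\alpha$ and
$$\tfrac12c_1|\iota(\alpha)|X\leq|\iota(x)|^d\leq c_1|\iota(\alpha)|X\qquad\text{for all }\iota:K\to\mathbb C.$$
If $c_1$ is small in terms of $F$, then $N(x)=\alpha t+\beta$ with $t\in[X]$ for each such $x$.

The norm maps generators of $\mathfrak a_v/\mathfrak m\mathfrak a_v$ to generators of $\mathfrak c_v/\alpha\oo$, and $\beta$ is in its image. At $\p\in\Sigma$ this follows from \eqref{cong} and the choice of $q$, since $\lambda_v^*$ is the norm of a unit there. At the other $\p\mid W$, the element $\beta$ is a unit by \eqref{cong}, and $\p$ is unramified. So at least
$$\#(\OO/\mathfrak m\OO)^\times/\#(\oo/\mathfrak m)^\times$$
classes modulo $\mathfrak m\mathfrak a_v$ are allowed. Each of them has $\asymp X^n|\mathfrak m|^{1-d}$ points in the region above.

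The region is a product of annuli with radii $X^{1/d+o(1)}$, and $|\mathfrak m|=X^{o(1)}$. So these points are equidistributed, with a power saving, modulo ideals prime to $W$ of norm up to a small fixed power of $X$. We discard the $x$ for which $N(x)$ is not $\epsilon_0$-rough. By the fundamental lemma of the sieve \cite[Chapter 6]{FI}, the number of remaining $x$ is
$$\gg X^n\prod_{\p\mid W}(1-|\p|^{-1})^{-1}\prod_{|\p|\leq X^{\epsilon_0}}\ \prod_{\mathfrak P\mid\p}(1-|\mathfrak P|^{-1})\gg\frac{X^n}{\cL},$$
where $\mathfrak P$ runs over primes of $K$. Each value $N(x)$ has $O(1)$ prime factors outside $W$. It therefore comes from $O(1)$ ideals $x\OO$, and each ideal has $O(1)$ generators in the region. Hence $z_v\in\mathcal S_v$ on a proportion $\gg1/\cL$ of $\Omega$. Thus \eqref{AB} is a $\delta$-family with $\delta=\delta(K/F,k)$.

\emph{Conclusion.} Theorem \ref{rec} gives an edge $e$ with $\langle\prod_{v\in e}A_v(v)\rangle>0$. The cases in which an exponent leaves $[J_0,2J_0)$ are negligible. So for some $g,\e,t$ and $\lambda$, the element $\xi=\xi(\e)(c_\e+u^2t)$ satisfies
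$$(1+\xi/\lambda_v)/u\in\mathcal S_v\qquad(v\in e).$$
Put $b=(\xi+\lambda)/u$. Then $b\equiv b_0\bmod u$, and
$$b+a_v=\lambda_v\cdot(1+\xi/\lambda_v)/u=N(x_v)\qquad\text{for some }x_v\in\mathfrak a_v.$$
For $\p\in\Sigma$, the quotient $x_v/x_{v,\p}$ is integral and has unit norm, so it is a unit.
\end{proof}

\section{Strong approximation modulo squarefree ideals}

Theorem \ref{core} does not let us choose the edge. We get around this by attaching a different congruence condition to each edge. Let $T=R^1_{K/F}\mathbb G_m$ be the norm one torus.

\begin{lem}\label{torus}
Let $\Sigma_1,\Sigma_2$ be disjoint finite sets of primes, those of $\Sigma_1$ being unramified in $K$. Then the closure of $T(F)$ in $\prod_{\p\in\Sigma_1\cup\Sigma_2}T(F_\p)$ contains $\prod_{\p\in\Sigma_1}T(F_\p)\times\{1\}$.
\end{lem}

\begin{proof}
Take a flasque resolution $1\to T'\to T''\to T\to1$ split by the Galois closure of $K/F$ (see \cite{CTS}). At $\p\in\Sigma_1$ the flasque torus $T'$ is split by a cyclic extension, so $H^1(F_\p,T')=0$ by the theorem of Endo and Miyata. Hence $T''(F_\p)\to T(F_\p)$ is onto. It remains to use weak approximation on the quasi-trivial torus $T''$.
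\end{proof}

Let $V$ be as in Theorem \ref{core}. Let $\Sigma_0$ consist of the primes which ramify in $K$ or have norm at most $\#V$.

\begin{lem}\label{real}
There are distinct $a_v\in\oo$, for $v\in V$, such that

(1) for each edge $e=(v_1,\dots,v_k)$ one has $a_{v_i}=o_e+N(\sigma_e)h_i$, with $o_e\in\oo$ and $0\neq\sigma_e\in\OO$;

(2) $1+a_v\in N(\OO_\p^\times)$ for all $v\in V$ and $\p\in\Sigma_0$.
\end{lem}

\begin{proof}
Choose an integer $c\geq1$ such that $cr/\rho^d\in\oo$ for all edges \eqref{edge}, and apply Proposition \ref{base} to the set of these numbers. For $\lambda\in\Lambda$ put $a_{(j,x)}=\lambda j+cux$. The image of an edge has common difference
$$\rho^d(\lambda+u\cdot cr/\rho^d),$$
which is a non-zero element of $N(\OO)$. The $a_v$ are distinct for all but at most $(\#V)^2$ values of $\lambda$. This gives (1). To obtain (2), multiply all the $a_v$ by the $d$-th power of an integer which is highly divisible by the primes of $\Sigma_0$.
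\end{proof}

\begin{thm}\label{main}
Let $K/F$ be an extension of number fields of degree $d$, and let $h_1,\dots,h_k\in\oo$ be distinct. There is an integer $D\geq1$ such that the $\oo$-scheme
$$\mathbf Y:\qquad N(x_i)=t+D^dh_i\quad(1\leq i\leq k),$$
with $x_i\in R_{\OO/\oo}\mathbb A^1$, has the following property: the reduction map $\mathbf Y(\oo)\to\mathbf Y(\oo/\q)$ is surjective for every squarefree ideal $\q$ prime to $D$.
\end{thm}

\begin{proof}
Take the $a_v$ from Lemma \ref{real}. Let $D_0\geq1$ be an integer divisible by the primes of $\Sigma_0$, by all differences $a_v-a_{v'}$ with $v\neq v'$, and by all the $\sigma_e$. By a \emph{solution} we mean a tuple $(t,x_i)\in F\times K^k$ with
$$N(x_i)=t+h_i,\qquad D_0x_i\in\OO.$$
It can be reduced modulo any $\q$ prime to $D_0$. Say that a squarefree $\q$ prime to $D_0$ is \emph{bad} if some point $(\bar t,\bar x_i)$ satisfying these equations modulo $\q$ is not the reduction of a solution. It suffices to find a multiple $D$ of $D_0$ such that no bad ideal is prime to $D$. The theorem then follows by the substitution $(t,x_i)\mapsto(D^dt,Dx_i)$.

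Suppose that there is no such $D$. Then we can attach to the edges $e$ pairwise coprime bad ideals $\q_e$, each with a point $(\bar t,\bar x_i)$ which is missed.

By Lemma \ref{torus} and Hensel's lemma, we can choose for each pair $(e,i)$ in turn a finite set $\mathcal T_{e,i}\subset T(F)$ which represents every element of norm $1$ in $(\OO/\q_e\OO)^\times$, and an element $0\neq\varrho_{e,i}\in\oo$ with $\varrho_{e,i}\mathcal T_{e,i}\subset\OO$. The lemma allows us to take $\varrho_{e,i}$ prime to $D_0$, to all the $\q_{e'}$ and to the elements $\varrho$ chosen earlier.

Let $\Sigma$ consist of $\Sigma_0$ and the primes dividing some $\q_e$ or $\varrho_{e,i}$. We now prescribe the local data of Theorem \ref{core}. Note that the $a_v$ are distinct modulo each $\p\in\Sigma\setminus\Sigma_0$, and that units are norms of units there.

If $\p\in\Sigma_0$, take $b_\p=1$ and use Lemma \ref{real}(2).

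If $\p\mid\varrho_{e,i}$, where $e=(v_1,\dots,v_k)$, take $x_{v_i,\p}=\varrho_{e,i}$ and $b_\p=\varrho_{e,i}^d-a_{v_i}$. All the other $b_\p+a_v$ are units, and hence norms.

If $\p\mid\q_e$, put $\bar b=N(\sigma_e)\bar t-o_e$, so that $\bar b+a_{v_i}\equiv N(\sigma_e\bar x_i)\bmod\p$. There is at most one $v\in V$ with $\bar b+a_v\equiv0\bmod\p$. If there is none, let $b_\p$ be any lift of $\bar b$. If there is one, put $b_\p=N(x_{v,\p})-a_v$. Here $x_{v,\p}$ is a lift of $\sigma_e\bar x_i$ with non-zero norm when $v=v_i$, and a uniformizer of $F_\p$ when $v\notin e$. All the remaining $b_\p+a_v$ are units. By Hensel's lemma we may choose the remaining $x_{v,\p}$ so that
$$x_{v_i,\p}\equiv\sigma_e\bar x_i\bmod\p\qquad(1\leq i\leq k).$$

Theorem \ref{core} now gives $b$, an edge $e=(v_1,\dots,v_k)$ and elements $x_{v_i}$. If $b$ is close enough to the $b_\p$, the units $x_{v_i,\p}/x_{v_i}$ have norm $1$ modulo $\p$ for every $\p\mid\q_e$. Choose $\tau_i\in\mathcal T_{e,i}$ congruent to them. Since $\varrho_{e,i}$ divides $x_{v_i}$, we have $\tau_ix_{v_i}\in\OO$. Therefore
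$$t=\frac{b+o_e}{N(\sigma_e)},\qquad x_i=\frac{\tau_ix_{v_i}}{\sigma_e}$$
is a solution. It reduces to $(\bar t,\bar x_i)$ modulo $\q_e$, which is a contradiction.
\end{proof}

\begin{cor}\label{single}
Let $P\in F[t]$ have degree $k$, leading coefficient $c$, and $k$ distinct roots in $F$. Assume that $c\in N(K^\times)F^{\times k}$; this holds if $P$ is monic, or if $k$ is prime to $d$. Then the variety $N(x)=P(t)$ has an affine $\oo$-model $\mathbf X$ such that $\mathbf X(\oo)\to\mathbf X(\oo/\q)$ is surjective for all squarefree $\q$ prime to a fixed integer.
\end{cor}

\begin{proof}
By rescaling $t$ and $x$, we may assume that $P=\prod(t+h_i)$ with $h_i\in\oo$. Take for $\mathbf X$ the model $N(x)=\prod(t+D^dh_i)$. The formula $x=\prod x_i$ defines a morphism $\mathbf Y\to\mathbf X$. Let $\p$ be unramified and prime to $D\prod_{i<j}(h_i-h_j)$. At a point of $\mathbf X(\oo/\p)$, at most one factor $t+D^dh_i$ vanishes. Write $k-1$ non-zero factors as norms of units $x_i$, and let $x=\prod x_i$ determine the last coordinate. Thus $\mathbf Y(\oo/\p)\to\mathbf X(\oo/\p)$ is onto, and Theorem \ref{main} applies.
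\end{proof}

\begin{cor}
The sets $\mathbf Y(\oo)$ and $\mathbf X(\oo)$ are not thin. In particular, they are Zariski dense in the generic fibres.
\end{cor}

\begin{proof}
Both generic fibres are geometrically integral. On a suitable dense open subset $U$, a thin set is contained in the images of the rational points of finitely many geometrically connected \'etale covers $U_j\to U$ of degree at least $2$. For each $j$ there are infinitely many $\p$ such that $U_j(\oo/\p)\to U(\oo/\p)$ is not onto (see \cite[\S3.6]{Se}). Choose a different large prime for each $j$, and a point outside the image modulo that prime. Choose also a point of $U$ modulo one further large prime. An integral point with these reductions lies outside the thin set.
\end{proof}

\begin{rem}\label{limits}
These results fall short of strong approximation with Brauer--Manin obstruction in two ways. First, a condition at a prime dividing $D$ would have to hold on all edges at once, and the method cannot arrange this. Second, a condition modulo $\p^2$ on one edge can force some other $b+a_v$ to have valuation $1$ at an inert prime. This is the only reason for taking $\q$ squarefree. We have not estimated $D$.
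\end{rem}

\section{Sums of two squares}

Wei and Xu \cite{WX} decide whether a given integer is a sum of two integral squares in certain quadratic fields. Theorem \ref{main} produces patterns of such sums in every number field.

\begin{prop}\label{squares}
Let $h_1,\dots,h_k\in\oo$ be distinct. There is an integer $D\geq1$ with the following property. Every residue class modulo a squarefree ideal $\q$ prime to $D$ contains infinitely many $t\in\oo$ such that each of
$$t+D^2h_1,\ \dots,\ t+D^2h_k$$
is a sum of two squares of elements of $\oo$.
\end{prop}

\begin{proof}
If $\sqrt{-1}\in F$, take $D=2$ and use $4z=(z+1)^2-(z-1)^2$. Otherwise apply Theorem \ref{main} to $K=F(\sqrt{-1})$, and let $D$ be twice the integer obtained there. Modulo an odd prime every element is a norm, so the theorem gives integral points with $t$ in any class modulo $\q$. Since $2\OO\subseteq\oo[\sqrt{-1}]$, multiplying the equations by $4$ turns the norms into sums of two squares in $\oo$. Adding further primes to $\q$ gives infinitely many $t$.
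\end{proof}

\begin{exa}
Let $F=\Q$ and $(h_i)=(0,1,2,3)$. One of any four consecutive integers is $3$ modulo $4$, so Proposition \ref{squares} fails with $D=1$. The change of model in Theorem \ref{main} therefore cannot be omitted. The $k$-tuples conjecture in \cite{Fr} predicts infinitely many translates with $D=1$ whenever no congruence prevents them, and we do not prove this.
\end{exa}

\begin{exa}
Let $a\in F^\times$ be a non-square, and let $P$ be a separable polynomial with all its roots in $F$, either monic or of odd degree. By Corollary \ref{single}, the affine Ch\^atelet surface $x^2-ay^2=P(t)$ has a model whose integral points are not thin, however large $\deg P$ is. Any two models agree outside finitely many primes. So on every model the $S$-integral points are not thin for some finite set $S$.
\end{exa}

\begin{thebibliography}{CTX}
\bibitem[AGP]{AGP} W. R. Alford, A. Granville and C. Pomerance, \emph{There are infinitely many Carmichael numbers}, Ann. of Math. 139 (1994).
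\bibitem[Be]{Be} J. Berg, \emph{Obstructions to integral points on affine Ch\^atelet surfaces}, arXiv:1710.07969.
\bibitem[B]{B} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem[BL]{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).
\bibitem[BM]{BM} T. D. Browning and L. Matthiesen, \emph{Norm forms for arbitrary number fields as products of linear polynomials}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem[CTH]{CTH} J.-L. Colliot-Th\'el\`ene and D. Harari, \emph{Approximation forte en famille}, J. reine angew. Math. 710 (2016).
\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).
\bibitem[CTX]{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. 145 (2009).
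\bibitem[CFZ]{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).
\bibitem[CZ]{CZ} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017).
\bibitem[DW]{DW} U. Derenthal and D. Wei, \emph{Strong approximation and descent}, J. reine angew. Math. 731 (2017).
\bibitem[Fr]{Fr} T. Freiberg, \emph{On the $k$-tuples conjecture for sums of two squares}, arXiv:2612.49952.
\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem[GT]{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).
\bibitem[Gu]{Gu} F. Gundlach, \emph{Integral Brauer--Manin obstructions for sums of two squares and a power}, J. Lond. Math. Soc. 88 (2013).
\bibitem[Ha]{Ha} D. Harari, \emph{Le d\'efaut d'approximation forte pour les groupes alg\'ebriques commutatifs}, Algebra Number Theory 2 (2008).
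\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016).
\bibitem[Ho]{Ho} C. Hooley, \emph{On the intervals between numbers that are sums of two squares II}, J. Number Theory 5 (1973).
\bibitem[Po]{Po} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014).
\bibitem[Se]{Se} J.-P. Serre, \emph{Topics in Galois Theory}, 2nd ed., A K Peters, 2008.
\bibitem[Ta]{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem[Wa]{Wa} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.
\bibitem[WX]{WX} D. Wei and F. Xu, \emph{Integral points for groups of multiplicative type}, Adv. Math. 232 (2013).
\end{thebibliography}

\end{document}
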